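\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ka}{\mathfrak a}
\newcommand{\vv}{\mathbf v}
\newcommand{\ee}{\mathbf e}
\newcommand{\EE}{\mathcal E}
\newcommand{\UU}{\mathcal U}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bmin}{\beta_{\min}}
\newcommand{\balg}{\beta_{\mathrm{alg}}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\begin{document}
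\title{The minimal Diophantine exponent of a flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a flag variety, almost all real points have the same exponent of
approximation by rational points. De Saxc\'e asked for the smallest value
of this exponent, and found it for Grassmannians. We determine it for every
split flag variety and every height, by a formula which involves only the
root system and can be evaluated to any precision. For the anticanonical
height we show that an algebraic point can be less well approximable than a
typical point, which answers another question of de Saxc\'e, and that a real
point can be less well approximable than every algebraic point. Finally, we
find all heights for which Dirichlet's theorem holds on the variety and on
all of its powers.
\end{abstract}
\maketitle

Let $G$ be a simply connected semisimple group which is split over $\Q$,
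with simple roots $\Pi=\{\alpha_1,\ldots,\alpha_r\}$, fundamental weights
$\omega_1,\ldots,\omega_r$, Weyl group $W$ and real Cartan subalgebra $\ka$.
Fix $I\subsetneq\Pi$, let $P=P_I$ be the standard parabolic subgroup whose
Levi factor has simple roots $I$, and let $X=G/P$. A weight
\[
\chi=\sum_{\alpha_i\notin I}n_i\omega_i\qquad(n_i\in\Z,\ n_i\geq1)
\]
embeds $X$ in the projective space of the irreducible representation
$V_\chi$. The \emph{height} $H(v)$ of $v\in X(\Q)$ is the norm of a
primitive integral vector representing $v$. Define $Y\in\ka$ by
$\alpha_i(Y)=0$ for $\alpha_i\in I$ and $\alpha_i(Y)=1$ otherwise. The root
spaces with $\alpha(Y)=-1$ determine an invariant distribution on $X(\R)$,
and $d$ denotes the associated \emph{Carnot--Carath\'eodory distance}. On
Grassmannians and quadrics it is a Riemannian distance.

For example, if $G=\SL_n$, then $X$ is the variety of flags
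$v=(v_{d_1}\subset\cdots\subset v_{d_k})$ of subspaces of prescribed
dimensions. The height is a product of powers of the covolumes $H(v_{d_i})$
of the lattices $v_{d_i}\cap\Z^n$. The \emph{anticanonical} height is the
one with exponents $d_{i+1}-d_{i-1}$, where $d_0=0$ and $d_{k+1}=n$.

This framework is due to de Saxc\'e \cite{Saxce1}, who developed in it the
theory of typical points and of algebraic points. Much less is known about
\emph{all} points, because the pigeonhole principle does not produce points
of $X$. Optimal analogues of Dirichlet's theorem have been proved for
quadrics \cite{KM,FKMS}, for products of projective lines \cite{FS}, and for
Grassmannians \cite{Saxce2}, where the problem goes back to Schmidt
\cite{Schmidt}. On a Grassmannian, no point has a smaller exponent than a
typical point. Here we treat all split flag varieties, and we will see that
the worst points can be of a quite different kind.

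{\bf Convention 1.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$.
Unless we say otherwise, $C$ depends only on $G$, $P$ and $\chi$.

{\bf Convention 2.} The space $\ka$ carries a $W$-invariant inner product,
and $\ka^+$ is the closed dominant chamber. A \emph{flat} is an intersection
of root hyperplanes; we count $\ka$ itself as a flat. The orthogonal
projection of $Y$ to a flat $L$ is denoted $Y_L$.

\section{Main results}

The \emph{Diophantine exponent} $\beta(x)$ of an irrational point
$x\in X(\R)$ is the supremum of the numbers $\beta$ such that
\[
d(x,v)\leq H(v)^{-\beta}\quad\text{for infinitely many }v\in X(\Q).
\]
For rational $x$ we put $\beta(x)=\infty$. Let $\bmin$ be the infimum of
$\beta(x)$ over $X(\R)$, and let $\balg$ be the infimum over the points with
real algebraic coordinates.

\begin{theorem*}[de Saxc\'e \cite{Saxce1,Saxce2}]
Almost every $x\in X(\R)$ has exponent $\beta(X):=1/\chi(Y)$. If $P$ is
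maximal, then $\balg=\beta(X)$. If $X$ is a Grassmannian, then
$\bmin=\beta(X)$.
\end{theorem*}

De Saxc\'e also observed that the equality $\balg=\beta(X)$ can fail for
some heights when $P$ is not maximal. The first open problem in
\cite[Chapitre 10]{Saxce1} concerns the minimal value of the exponent. We
divide it into three questions:
\begin{itemize}
\item[1.] What is $\bmin$?
\item[2.] For the anticanonical height, is it always true that
$\balg\geq\beta(X)$?
\item[3.] Is it always true that $\bmin=\balg$?
\end{itemize}
The setting of \cite{Saxce1} allows non-split groups as well. We answer
question 1 for split groups only. The answer to questions 2 and 3 is no,
already for $G=\SL_n$.

\subsection{The minimal exponent}
Call a root $\alpha$ \emph{admissible} if $\alpha(Y)\geq0$. The \emph{fold}
along an admissible root $\alpha$ is the map
\[
F_\alpha:\ka\to\ka,\qquad F_\alpha(z)=z-\max(\alpha(z),0)\,\alpha^\vee .
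\]
It reflects the half-space $\{\alpha>0\}$ and fixes the other half-space.

\begin{definition*}
A \emph{folded path} is a right-continuous map $s$ from an interval to
$\ka$ which moves with velocity $Y$, except at a locally finite set of
times, at each of which finitely many folds are applied to it. It is
\emph{self-similar} if it is defined on $(0,\infty)$ and
$s(\lambda t)=\lambda s(t)$ for some $\lambda>1$ and all $t$. In that case
we call $(1,\lambda]$ a \emph{period}, and we put
\[
\kappa(s)=\inf_{t>0}\frac{\chi(tY-s(t))}{t}.
\]
\end{definition*}

\begin{theorem}\label{theoremformula}
For every split flag variety and every height,
\[
\frac1{\bmin}=\sup\{\kappa(s):s\text{ is a self-similar folded path}\}.
\]
Moreover, if $\kappa_n$ is the supremum over the paths with at most $n$
folds in a period, then
$0\leq 1/\bmin-\kappa_n\lesssim(\log\log n)^{-1/r}$ for $n\geq3$.
\end{theorem}

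\begin{remark*}
Once the sequence of roots is fixed, a self-similar path is described by
finitely many real parameters subject to semialgebraic conditions over $\Q$.
By the Tarski--Seidenberg theorem, each $\kappa_n$ is therefore an algebraic
number which can be computed. So $\bmin$ is a computable real number.
\end{remark*}

The formula gives the following bound, which is valid for every choice of
the invariant inner product.

\begin{corollary}\label{corollarybound}
Every $x\in X(\R)$ satisfies
$\displaystyle\beta(x)\geq\frac{2}{\chi(Y)+|\chi|\,|Y|}$.
\end{corollary}

This bound equals $\beta(X)$ when $\chi$ is proportional to $\lb Y,\cdot\rb$.
It can also be sharp when it is smaller than $\beta(X)$; an example is given
in Section \ref{sectionexamples}. Next we answer questions 2 and 3.

\begin{theorem}\label{theoremalgebraic}
On the variety of flags $v_1\subset v_4\subset\R^8$ with the anticanonical
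height,
\[
\balg\leq\frac{15}{346}<\frac1{23}=\beta(X).
\]
\end{theorem}

\begin{theorem}\label{theoremreal}
We have $\bmin<\balg=\beta(X)$ in each of the following cases.
\begin{itemize}
\item[(i)] $X$ is the variety of flags $v_m\subset v_{m+1}\subset\R^{2m+1}$,
the height is $H(v_m)^aH(v_{m+1})^b$, and
\[
\frac{|a-b|}{a+b}>\frac{4m+2}{m(m+1)}.
\]
\item[(ii)] $X$ is the variety of flags
$v_1\subset v_6\subset v_{14}\subset v_{19}\subset\R^{20}$, with the
anticanonical height.
\end{itemize}
\end{theorem}

The condition in (i) holds for $(m,a,b)=(4,20,1)$, and for any $a\neq b$
once $m$ is large.

\subsection{More precise results}
Say that \emph{Dirichlet's theorem holds} on $X$ if there is a constant $C$
such that, for every irrational $x\in X(\R)$,
\[
d(x,v)\leq C\,H(v)^{-\beta(X)}\quad\text{for infinitely many }v\in X(\Q).
\]
Call $\chi$ \emph{balanced} if $\chi=\lb Y,\cdot\rb$ for some $W$-invariant
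inner product. Equivalently, on each simple factor of $G$, the weight $\chi$
is a multiple of the Killing dual of $Y$. We regard $X^k$ as a flag variety
of $G^k$, whose height is the product of the heights of the coordinates.

\begin{theorem}\label{theoremdirichlet}
The following are equivalent:
\begin{itemize}
\item[(A)] $\chi$ is balanced.
\item[(B)] Dirichlet's theorem holds on $X^k$ for every $k\geq1$.
\item[(C)] The minimal exponent of $X^k$ is $\beta(X^k)$ for every $k\geq1$.
\end{itemize}
\end{theorem}

\begin{example*}
Every $X$ has a balanced height. For $\SL_n$ it is
$H(v)=\prod_iH(v_{d_i})$, and this height therefore satisfies Dirichlet's
theorem for flags of any type. For complete flags in $\R^n$ the exponent is
$12/(n^3-n)$. More generally, if $G$ is simply laced and $I=\emptyset$, then
the anticanonical height is balanced.
\end{example*}

\subsection{Techniques}
Following \cite{Saxce1}, we read the approximations to $x$ from a diagonal
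orbit in $G(\R)/G(\Z)$. The vector $s(t)$ records both the depth of this
orbit in the cusp and the position of the flow relative to the cusp. The
logarithmic height needed to approximate $x$ within $e^{-t}$ is then at most
about $\chi(tY-s(t))$. Folds are $1$-Lipschitz, so errors made along the
orbit add up but are never amplified. This lets us replace the orbit by an
exact folded path and then close the path up. Conversely, the folds of a
path serve as the partial quotients of a continued fraction in $G(\Z)$.

Piecewise linear models for diagonal orbits of $\SL_n$ are the subject of
the parametric geometry of numbers \cite{SS,Roy,DFSU,Solan}. Our paths are
also related to the Hecke paths of Kapovich and Millson \cite{KapMil}, which
model geodesics in buildings. For products of projective lines, folded paths
are essentially the data progressions of Fishman and Simmons \cite{FS}, and
we use two devices found there. One is a quadratic potential, which is a
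variance in \cite{FS} and $|s|^2$ here; de Saxc\'e's argument for
Grassmannians \cite{Saxce2} is in a similar spirit. The other is the
interlacing of geometric progressions in the factors of a product.

\subsection{Summary of the paper}
Section \ref{sectionprelim} collects lemmas on folded paths and on diagonal
orbits. Theorem \ref{theoremformula} and its corollary are proved in Section
\ref{sectionformula}, the counterexamples in Section \ref{sectionexamples},
and Theorem \ref{theoremdirichlet} in Section \ref{sectiondirichlet}.
Section \ref{sectionquestions} lists some open questions. Appendix
\ref{appendix} recalls the standard facts that we use about $G$ and $d$.

\section{Preliminaries}\label{sectionprelim}

\subsection{Lemmas concerning folded paths}
Folds preserve norms and are $1$-Lipschitz. Also $\chi(\alpha^\vee)\geq0$
for every admissible $\alpha$, so $\chi(tY-s(t))$ is nondecreasing along a
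folded path.

The Lipschitz property lets us \emph{glue} paths. Suppose we are given
folded paths on consecutive intervals, whose endpoints need not match. Start
at the initial point of the first, and perform all of their folds at the
prescribed times. The result is a folded path whose distance from each piece
is at most the sum of the mismatches.

A \emph{slide} along a flat $L$ is a motion inside $L$ with velocity $Y_L$.

\begin{lemma}\label{lemmaslide}
For every integer $m\geq1$, a slide of duration $T$ lies within
$O(T/\sqrt m)$ of a folded path with the same initial point and $O(m)$
folds.
\end{lemma}
\begin{proof}
The roots vanishing on $L$ form a root system $\Psi$ whose coroots span
$L^\perp$. Move with velocity $Y$. After each time step of length $T/m$,
fold along simple roots of $\Psi$ until every positive root of $\Psi$ is
nonpositive at the current point. This takes $O(1)$ folds and does not
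affect the $L$-component. Let $z_j$ be the $L^\perp$-component after $j$
steps. For $\Psi$, the vector $z_j$ is antidominant and $Y-Y_L$ is dominant,
so their inner product is nonpositive. Hence
\[
|z_{j+1}|^2=|z_j+(T/m)(Y-Y_L)|^2\leq|z_j|^2+(T/m)^2|Y|^2 .
\]
Since $z_0=0$, we get $|z_j|\leq T|Y|/\sqrt m$ for $j\leq m$.
\end{proof}

\begin{lemma}\label{lemmaclosing}
Let $s$ be a folded path on $[t_0,\lambda t_0]$, where $t_0>0$ and
$\lambda>1$. There is a self-similar folded path $\tilde s$, with multiplier
$\lambda$ and the same folds on this interval, such that
\[
|\tilde s(t)-s(t)|\leq\frac{|s(\lambda t_0)-\lambda s(t_0)|}{\lambda-1}
\qquad(t_0\leq t\leq\lambda t_0).
\]
\end{lemma}
\begin{proof}
Let $f(z)$ be the endpoint of the path which starts at $z$ and uses the
folds of $s$. The map $f/\lambda$ is a contraction of ratio $1/\lambda$, so
it has a fixed point $z$, and
$|z-s(t_0)|\leq|s(\lambda t_0)/\lambda-s(t_0)|/(1-1/\lambda)$. The path
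which starts at $z$ ends at $\lambda z$, so it extends self-similarly.
\end{proof}

A \emph{generalized path} is a locally finite succession of slides and
folds. Apply Lemma \ref{lemmaslide} to the slides in one period of a
self-similar generalized path, glue, and apply Lemma \ref{lemmaclosing}.
This proves:

\begin{corollary}\label{corollarygeneralized}
The supremum in Theorem \ref{theoremformula} does not change if self-similar
generalized paths are allowed.
\end{corollary}

\subsection{Reduction theory}
We use the notation of Appendix \ref{appendix}. In particular $\Gamma=G(\Z)$,
$K$ is a maximal compact subgroup, $B$ is the Borel subgroup, $N$ is its
unipotent radical, and $e_i$ is the highest weight vector of the fundamental
representation $V_i$. Write the Iwasawa decomposition of $g\in G(\R)$ as
$g=k\exp(-c(g))n$, so that
\[
\omega_i(c(g))=-\log\|ge_i\|.
\]
For $R\geq1$, call $g$ \emph{$R$-reduced} if $\alpha_i(c(g))\geq-R$ for all
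$i$, and \emph{reduced} if it is $1$-reduced. The next lemma is classical.
We include the proof because we need the dependence on $R$.

\begin{lemma}\label{lemmareduction}
\begin{itemize}
\item[(i)] For every $g$ there is $\gamma\in\Gamma$ such that $g\gamma$ is
reduced and $\omega_i(c(g\gamma))\geq\omega_i(c(g))$ for all $i$.
\item[(ii)] If $g$ is $R$-reduced, then
$-\log\|g\vv\|\leq\omega_i(c(g))+O(R)$ for all nonzero $\vv\in V_i(\Z)$.
\item[(iii)] There is a constant $C_0$ with the following property. If
$\gamma\in\Gamma$ and both $g$ and $g\gamma$ are $R$-reduced, then
$c(g\gamma)=c(g)+O(R)$, and $\gamma e_i=\pm e_i$ whenever
$\alpha_i(c(g))>C_0R$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Among the $\gamma$ with $\|g\gamma e_i\|\leq\|ge_i\|$ for all $i$,
choose one which minimizes $\prod_i\|g\gamma e_i\|$. The group
$\phi_{\alpha_i}(\SL_2(\Z))$ fixes $e_j$ for $j\neq i$, and its orbit
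through $e_i$ is the set of primitive vectors in a lattice of rank two, with
weights $\omega_i$ and $\omega_i-\alpha_i$. The image of this lattice under
$g\gamma$ has covolume $\|g\gamma e_i\|^2e^{\alpha_i(c(g\gamma))}$, and
$g\gamma e_i$ is a shortest vector in it. So
$e^{\alpha_i(c(g\gamma))}\geq\sqrt3/2>e^{-1}$.

(ii) Let $\mu$ be minimal among the weights occurring in $\vv$. The
$\mu$-component of $\vv$ is integral and is not changed by $N(\R)$. Hence
$-\log\|g\vv\|\leq\mu(c(g))+O(1)$. Now use that $\omega_i-\mu$ is a sum of
$O(1)$ simple roots.

(iii) The first assertion follows by applying (ii) to both $g$ and
$g\gamma$. If $\vv=\gamma e_i\neq\pm e_i$, then $\mu\neq\omega_i$ in the
proof of (ii), and so $\alpha_i$ occurs in $\omega_i-\mu$. Therefore
$\omega_i(c(g\gamma))\leq\omega_i(c(g))-\alpha_i(c(g))+O(R)$, which forces
$\alpha_i(c(g))\leq C_0R$.
\end{proof}

\subsection{The flow on complete flags}
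Let $a_t=\exp(-tY)$, and let $M$ be the centralizer of $Y$. For
$\xi=gB\in(G/B)(\R)$ put
\[
y(\xi)=\frac{d}{dt}\Big|_{t=0}c(a_tg).
\]
This is a smooth, hence bounded, function of $\xi$. The number
$\omega_i(y(\xi))$ is the mean of the eigenvalues of $Y$ on $V_i$, weighted
by the squared norms of the components of $ge_i$. Its derivative along the
flow is $-2$ times the corresponding variance. In particular,
\begin{equation}\label{monotone}
t\mapsto\omega_i(y(a_t\xi))\text{ is nonincreasing, and }
t\mapsto y(a_t\xi)\text{ has total variation }O(1).
\end{equation}
By the Bruhat decomposition, the fixed points of the flow form the union of
the compact sets $Z_w=M(\R)wB/B=(K\cap M)wB/B$, $w\in W$. Let $K_\eta$ be
the open $\eta$-ball around the identity in $K$. We say that $\xi$ has
\emph{type $w$ at precision $\eta$} if $\xi\in K_\eta Z_w$. Precisions are
always at most a sufficiently small constant $\eta_0$.

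For $J\subset\Pi$, let $\ka_J$ be the flat on which the roots in $J$ vanish,
and let $\pi_J$ be the orthogonal projection to $\ka_J$. Note that
$\pi_J(z)$ is determined by the numbers $\omega_i(z)$, $\alpha_i\notin J$.

\begin{lemma}\label{lemmatypes}
Fix a precision $\eta$.
\begin{itemize}
\item[(i)] There is $T_\eta\geq1$ such that every orbit $(a_t\xi)$ has a
type at some time in every interval of length $T_\eta$.
\item[(ii)] If $\xi$ has type $w$, then $y(\xi)=w^{-1}Y+O(\eta)$.
\item[(iii)] Let $\xi,\xi'$ have types $w,w'$. Suppose that for some
$t\geq0$ the flags $a_t\xi$ and $\xi'$ have the same image in $G/P_J$. Then
for every $z\in\ka_J\cap\ka^+$, the vector $w'z$ is obtained from $wz$ by
$O(1)$ folds.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The variances above vanish simultaneously only at fixed points. So on
the compact set of flags without a type, the bounded function
$\sum_i\omega_i\circ y$ decreases along the flow at a rate bounded away from
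zero.

(ii) We have $y=w^{-1}Y$ on $Z_w$.

(iii) An element of $K_\eta$ can be written as $up$, where $p$ lies in the
opposite parabolic $P^-(\R)$, and $u=1+O(\eta)$ lies in the unipotent
radical of $P$. For $t\geq0$ we still have $a_tua_{-t}=1+O(\eta)$. So the
image of $\xi'$ in $G/P_J$ is within $O(\eta)$ of the orbit $P^-wP_J/P_J$.
The image of $Z_{w'}$ is a compact subset of a single $P^-$-orbit. Thus it
either lies in the Zariski closure of $P^-wP_J/P_J$ or has positive distance
from that closure. If $\eta_0$ is small, only the first case can occur.

The set $P^-wP_J$ is the union of the cells $B^-\bar wB$ with
$\bar w\in W_IwW_J$. Hence $w'\geq\bar w$ in the Bruhat order for some such
$\bar w$. The vector $\bar wz\in W_Iwz$ is obtained from $wz$ by reflections
$r_\alpha$ with $\alpha(Y)=0$. At any given point, such a reflection agrees
with one of the folds $F_{\pm\alpha}$. Next, one passes from $\bar w$ to
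$w'$ by steps $w_1\mapsto r_\alpha w_1$ with $\alpha>0$ and
$w_1^{-1}\alpha>0$. In such a step $\alpha(w_1z)\geq0$, because $z$ is
dominant. So $r_\alpha w_1z=F_\alpha(w_1z)$.
\end{proof}

\subsection{Producing rational points}
Let $o$ be the base point of $X$. Given $x\in X(\R)$, choose $k_x\in K$ with
$x=k_xo$, and put
\[
g_t=a_tk_x^{-1},\qquad
h_x(t)=\min\{\log H(v):v\in X(\Q),\ d(x,v)\leq e^{-t}\}.
\]
The function $h_x$ is nondecreasing, and the definition of $\beta(x)$ gives
\begin{equation}\label{betah}
\frac1{\beta(x)}=\liminf_{t\to\infty}\frac{h_x(t)}t.
\end{equation}
Since $c(g_0)=0$ and $y$ is bounded, $c(g_t)=O(t)$. So by Lemma
\ref{lemmareduction}(iii),
\begin{equation}\label{linear}
|c(g_t\gamma)|\lesssim1+t\quad
\text{whenever $t\geq0$, $\gamma\in\Gamma$ and $g_t\gamma$ is reduced.}
\end{equation}

\begin{lemma}\label{lemmapoint}
Let $t\geq0$ and $\gamma\in\Gamma$. If $g_t\gamma$ is $R$-reduced and
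$g_t\gamma B$ has type $w$ at precision $\eta_0$, then
\[
h_x(t)\leq\chi\big(tY-w\,c(g_t\gamma)\big)+O(R).
\]
\end{lemma}
\begin{proof}
Write $g_t\gamma=k\exp(-c)n$, so that $kw^{-1}\in K_{\eta_0}(K\cap M)$. Fix
a compact set $\Omega\subset N(\R)$ with $\Omega N(\Z)=N(\R)$. Let
$q=\lceil e^R/\eta_0\rceil$, and let $\tau$ be the product of the elements
$\alpha^\vee(q)$ over all positive roots $\alpha$. Then $\alpha_i(\tau)=q^2$
for all $i$. Choose $\nu\in\tau^{-1}N(\Z)\tau$ with
$n\nu\in\tau^{-1}\Omega\tau$, and put $n'=\exp(-c)n\nu\exp(c)$. This element
is obtained from an element of $\Omega$ by a conjugation which multiplies
each simple root space by at most $q^{-2}e^R\leq\eta_0$. So
$n'=1+O(\eta_0)$, and
\[
g_t\gamma\nu w^{-1}=kn'w^{-1}\exp(-wc).
\]
Consider the rational point $v=\gamma\nu w^{-1}o$. By taking $\eta_0$ small,
we make $g_tv=kn'w^{-1}o$ as close to $o$ as we like. Then \eqref{dilation}
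gives $d(x,v)=d(o,a_{-t}g_tv)\leq e^{-t}$.

The vector $\vv=\gamma\nu w^{-1}e_\chi$ represents $v$, and $q^m\vv$ is
integral for some $m=O(1)$. By \eqref{ell},
\[
H(v)\leq q^m\|k_x^{-1}\vv\|\lesssim q^m|\ell(k_x^{-1}\vv)|
=q^me^{t\chi(Y)}|\ell(g_t\vv)|\lesssim q^me^{t\chi(Y)-\chi(wc)} .
\]
Since $\log q=O(R)$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{theoremformula} and Corollary
\ref{corollarybound}}\label{sectionformula}

\subsection{From points to paths}

\begin{proposition}\label{proptracking}
Suppose that $\kappa>0$ and that $h_x(t)\geq\kappa t$ for all large $t$. Let
$\Lambda\geq2$ and $m\geq1/\eta_0$ be integers. Then for some $t_0>0$ there
is a folded path $s$ on $[t_0,\Lambda t_0]$, with $O(\Lambda4^mm^3)$ folds,
such that
\[
|s(t)|\lesssim t+\Lambda t_0/m\quad\text{and}\quad
\chi(tY-s(t))\geq\kappa t-O(\Lambda t_0/m).
\]
\end{proposition}
\begin{proof}
We work at precision $\eta=1/m$. Let $t_0$ be a large multiple of $4^m$. For
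each integer $t\in[t_0/2,(\Lambda+1)t_0]$, choose $\gamma_t\in\Gamma$ such
that $g_t\gamma_t$ is reduced, and put $c_t=c(g_t\gamma_t)$.

We first choose a step length $T$ such that $c_t$ is usually either far from
a wall or very near it, compared to $T$. With a constant $C_2$ to be
specified below, let
\[
\EE_T(t)=\sum_{i\,:\,|\alpha_i(c_t)|\leq C_2T}|\alpha_i(c_t)|.
\]
Let $T$ range over the $m$ integers $2^{-j}t_0$, $m<j\leq2m$. Summing a
geometric series gives $\sum_T\EE_T(t)/T\leq2rC_2$ for each $t$. So for one
of these $T$ we have $T^{-1}\sum_t\EE_T(t)\lesssim\Lambda t_0/m$. Hence
there is a residue class modulo $T$ whose members $t_1<t_2<\cdots$ in
$[t_0/2,(\Lambda+1)t_0]$ satisfy
\begin{equation}\label{errors}
\sum_n\EE_T(t_n)\lesssim\Lambda t_0/m .
\end{equation}
The intervals $[t_n,t_{n+1}]$ cover $[t_0,\Lambda t_0]$, and there are
$O(\Lambda4^m)$ of them. Since $t_0$ is large, $T_\eta\leq T/m$.

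Cut $[t_n,t_n+T]$ into $m$ equal pieces. For $0\leq j<m$, let $w_{n,j}$ be a
type which the flag $g_t\gamma_{t_n}B$ has at some time $t$ in the $j$th
piece. Put $z_n=w_{n,0}c_{t_n}$. Since $h_x$ is nondecreasing, Lemma
\ref{lemmapoint} with $R=O(T/m)$ gives
\begin{equation}\label{gridheights}
\kappa t_n\leq h_x(t_n)\leq\chi(t_nY-z_n)+O(T/m).
\end{equation}
In particular $\kappa\lesssim1$, by \eqref{linear}.

\begin{claim}
There is a generalized path on $[t_n,t_{n+1}]$, with $m$ slides and $O(m)$
folds, which starts within $O(\EE_T(t_n))$ of $z_n$ and ends within
$O(\EE_T(t_{n+1})+T/m)$ of $z_{n+1}$.
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\triangleleft$}
Write $c,c',\gamma,\gamma'$ for $c_{t_n},c_{t_{n+1}},\gamma_{t_n},
\gamma_{t_{n+1}}$. Let $J=\{\alpha_i:\alpha_i(c)\leq C_1T\}$, where $C_1$ is
a large constant. The element $g_{t_n}\gamma'$ is $O(T)$-reduced. So Lemma
\ref{lemmareduction}(iii) shows that $c'=c+O(T)$, and that
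$\gamma'e_i=\pm\gamma e_i$ for $\alpha_i\notin J$. Thus
\begin{equation}\label{sameflag}
\gamma P_J=\gamma'P_J\quad\text{and}\quad
\pi_J(c(g_{t_{n+1}}\gamma))=\pi_J(c').
\end{equation}
Choose $C_2=C_1+O(1)$ so that all roots in $J$ contribute to both
$\EE_T(t_n)$ and $\EE_T(t_{n+1})$. Then
\begin{equation}\label{projections}
|c-\pi_J(c)|\lesssim\EE_T(t_n),\qquad|c'-\pi_J(c')|\lesssim\EE_T(t_{n+1}).
\end{equation}

Let $\bar c$ be the continuous path in $\ka_J$ which starts at $\pi_J(c)$
and has velocity $\pi_J(w_{n,j}^{-1}Y)$ on the $j$th piece. By Lemma
\ref{lemmatypes}(ii), \eqref{monotone} and the usual estimate for Riemann
sums,
\[
\frac Tm\sum_jw_{n,j}^{-1}Y=\int_{t_n}^{t_{n+1}}y(g_t\gamma B)\,dt+O(T/m)
=c(g_{t_{n+1}}\gamma)-c+O(T/m).
\]
So by \eqref{sameflag}, the path $\bar c$ ends within $O(T/m)$ of
$\pi_J(c')$.

Next we check that $\bar c$ stays in $\ka^+$. We have
$c-\pi_J(c)=\sum_{\alpha\in J}\alpha(c)\varpi_\alpha$, where the
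$\varpi_\alpha$ are the fundamental coweights of the root system generated
by $J$. These are nonnegative combinations of the coroots of $J$. So for
$\alpha_i\notin J$ we have $\alpha_i(\varpi_\alpha)\leq0$. Since
$\alpha(c)\geq-1$, it follows that $\alpha_i(\pi_J(c))\geq C_1T-O(1)$. The
speed of $\bar c$ is at most $|Y|$, so $\bar c$ stays dominant if $C_1$ is
large.

On the $j$th piece, $w_{n,j}\bar c$ is a slide along the flat
$w_{n,j}\ka_J$. By Lemma \ref{lemmatypes}(iii), consecutive slides are
joined by $O(1)$ folds. By the same lemma and \eqref{sameflag}, we can fold
the endpoint of the last slide to $w_{n+1,0}\bar c(t_{n+1})$. Now
\eqref{projections} gives the claim.
\end{proof}

By Lemma \ref{lemmaslide}, each slide can be replaced by a folded path with
$O(m^2)$ folds, at the cost of an error $O(T/m^2)$. Glue all the pieces. By
\eqref{errors}, the resulting path satisfies
$s(t_n)=z_n+O(\Lambda t_0/m)$ for all $n$. The bound on $|s|$ follows from
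\eqref{linear}. The other bound follows from \eqref{gridheights}, because
$\chi(tY-s(t))$ is nondecreasing and $\kappa T\lesssim t_0/m$.
\end{proof}

\subsection{From paths to points}

\begin{proposition}\label{proprealization}
For every self-similar folded path $s$ there is $x\in X(\R)$ with
$1/\beta(x)\geq\kappa(s)$.
\end{proposition}
\begin{proof}
In this proof constants may depend on $s$. We may assume that
$\kappa=\kappa(s)>0$. Restrict $s$ to $[1,\infty)$, and discard the folds
which have no effect. A fold along a root $\alpha$ with $\alpha(Y)=0$ can be
removed by applying $r_\alpha$ to the rest of the path, since $r_\alpha$
fixes $Y$ and $\chi$. Let the remaining folds take place at times
$t_1\leq t_2\leq\cdots$, along roots $\rho_k$ with $\rho_k(Y)\geq1$. There
are infinitely many of them, since $\kappa>0$. The value $b_k$ of $tY-s(t)$
after the $k$th fold satisfies
\begin{equation}\label{recursion}
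b_k=b_{k-1}+\delta_k\rho_k^\vee,\qquad\delta_k=\rho_k(t_kY-b_{k-1}).
\end{equation}
We have $\chi(b_k)\geq\kappa t_{k+1}$. By self-similarity, $t_k$ grows
exponentially and $\delta_k/t_k$ is bounded below by a positive constant.

{\bf Step 1: Adjusting the times.} Starting from a large index, replace each
$t_k$ in turn by a number in $[t_k+k^2,t_k+k^2+1]$, and recompute $\delta_k$
and $b_k$ from \eqref{recursion}. Since
$b_k=r_{\rho_k}b_{k-1}+t_k\rho_k(Y)\rho_k^\vee$, these quantities change by
$O(k^3)$. So $\delta_k$ stays positive. As the new $t_k$ varies, $\delta_k$
covers an interval of length at least $1$, so we can arrange that
$e^{\delta_k}$ is an integer. Drop the initial terms and renumber. We may
now assume that \eqref{recursion} holds with $e^{\delta_k}\in\Z$ for all
$k\geq1$, that all the gaps $t_{k+1}-t_k$ exceed a constant of our choice,
and that
\begin{equation}\label{heightsb}
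\chi(b_k)\geq(\kappa-o(1))\,t_{k+1}.
\end{equation}

{\bf Step 2: The continued fraction.} Put
\[
\gamma_k=\phi_{\rho_k}\begin{pmatrix}e^{\delta_k}&-1\\1&0\end{pmatrix}
\in\Gamma,\qquad
j_k=\phi_{\rho_k}\begin{pmatrix}1&-1\\1&0\end{pmatrix},\qquad
f_k=a_{-t_k}j_ka_{t_k}.
\]
For $z=t_kY-b_{k-1}$ we have
\[
\exp(-z)\gamma_k\exp(z)=\phi_{\rho_k}
\begin{pmatrix}e^{\delta_k}&-e^{-\delta_k}\\e^{\delta_k}&0\end{pmatrix}
=j_k\exp(\delta_k\rho_k^\vee).
\]
This rearranges to
\begin{equation}\label{intertwine}
\exp(b_{k-1})\gamma_k=f_k\exp(b_k).
\end{equation}

Let $D(p,\eps)$ denote the closed ball in the open cell $(\UU,d_0)$. There
are only finitely many possibilities for $j_k$, and $j_ko\in\UU$. So there
are $\theta>0$ and $C\geq2$, depending only on $G$, $P$ and $\chi$, such
that
\begin{itemize}
\item[(a)] $j_kD(o,2\theta)\subset D(o,C)$;
\item[(b)] $j_kD(p,\eps)\supset D(j_kp,\eps/C)$ for $p\in D(o,\theta)$ and
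$\eps\leq\theta$;
\item[(c)] $|\ell(j_k\vv)|\geq|\ell(\vv)|/C$ if $\vv$ represents a point of
$D(o,2\theta)$.
\end{itemize}
By \eqref{dilation} and \eqref{ell}, properties (b) and (c) hold for $f_k$
with $\theta e^{-t_k}$ in place of $\theta$. Put $D_k=D(o,\theta e^{-t_k})$.
Since the gaps are large, (a) gives $f_kD_k\subset D_{k-1}$ for $k\geq2$. By
compactness there are points $p_k\in D_k$ $(k\geq1)$ and $p_0\in\UU$ such
that $p_{k-1}=f_kp_k$ for all $k\geq1$. Let $x=\exp(-b_0)p_0$.

{\bf Step 3: Bounding the heights.} Let $k$ be large, and let $v$ be a
rational point with $d(x,v)\leq C^{-2k}e^{-t_k}$. Represent $v$ by a
primitive vector $\vv$, and put
\[
\vv_i=\exp(b_i)\gamma_i^{-1}\cdots\gamma_1^{-1}\vv\qquad(0\leq i\leq k).
\]
By \eqref{intertwine}, $\vv_{i-1}=f_i\vv_i$. The point represented by
$\vv_i$ lies in $D(p_i,\theta C^{i-k}e^{-t_k})$. Indeed, this holds for
$i=0$ because $k$ is large, and it follows for $i\leq k$ by induction from
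(b). In particular $\ell(\vv_k)\neq0$. But $\ell(\vv_k)$ is an integer
multiple of $e^{\chi(b_k)}$. Hence by (c),
\[
H(v)\gtrsim|\ell(\vv_0)|\geq C^{-k}|\ell(\vv_k)|\geq C^{-k}e^{\chi(b_k)}.
\]
So $h_x(t)\geq\chi(b_k)-O(k)$ for $t\geq t_k+2k\log C$. Since $k=o(t_k)$,
the proposition follows from \eqref{heightsb} and \eqref{betah}.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{theoremformula}]
Proposition \ref{proprealization} shows that $\kappa(s)\leq1/\bmin$ for
every self-similar folded path $s$. For the converse, let
$0<\kappa<1/\bmin$, and choose $x$ with $1/\beta(x)>\kappa$. Given a small
$\eps>0$, apply Proposition \ref{proptracking} with
\[
A=\lceil C\eps^{-r}\rceil,\qquad\Lambda=2^A,\qquad
m=\lceil\Lambda/\eps\rceil .
\]
We get a path with $|s(t)|\lesssim t$ and
$\chi(tY-s(t))\geq(\kappa-O(\eps))t$, where the implied constants do not
depend on $C$. If $C$ is large, then two of the points $s(2^jt_0)/(2^jt_0)$,
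$0\leq j\leq A$, are within $\eps$ of each other. Apply Lemma
\ref{lemmaclosing} between the two corresponding times. Since
$\lambda\geq2$, this moves $s(t)$ by at most $2\eps t$. We obtain a
self-similar path $\tilde s$ with $\kappa(\tilde s)\geq\kappa-O(\eps)$ and
with at most $\exp\exp(O(\eps^{-r}))$ folds in a period. The constants do
not depend on $x$ or $\kappa$, so both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollarybound}]
Let $s$ be a self-similar folded path. Folds preserve norms, so
$|s(t)|^2/t^2$ is continuous. It is periodic in $\log t$, and therefore
attains its minimum at some $t$. Its right derivative there is nonnegative,
which means that $\lb s(t),tY-s(t)\rb\geq0$. Thus $b=Y-s(t)/t$ satisfies
$|b-Y/2|\leq|Y|/2$. Hence
$\kappa(s)\leq\chi(b)\leq(\chi(Y)+|\chi|\,|Y|)/2$.
\end{proof}

\section{Proof of Theorems \ref{theoremalgebraic} and
\ref{theoremreal}}\label{sectionexamples}

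In this section $G=\SL_n$. We identify $\ka$ and its dual with the vectors
in $\R^n$ whose coordinates sum to zero. For $S\subset\{1,\ldots,n\}$ write
$z(S)=\sum_{i\in S}z_i$, and let $\mathbf 1_S=\sum_{i\in S}\ee_i$. A flat
$L$ consists of the vectors which are constant on the blocks of a partition.
The value of $Y_L$ on a block is the mean of $Y$ on that block, so
\begin{equation}\label{blocks}
\chi(Y_L)=\sum_{\text{blocks }S}\frac{Y(S)\chi(S)}{|S|}.
\end{equation}

\subsection{Algebraic points}
The next lemma is essentially de Saxc\'e's formula
\cite[Th\'eor\`eme 5.3.1]{Saxce1}. We give a short proof in our notation. It
uses the following form of Schmidt's subspace theorem \cite[Theorem 3]{BS}:
if $A$ is an invertible matrix with real algebraic entries and $(a_t)$ is a
unimodular one-parameter group of diagonal matrices, then the length
$\lambda_1(t)$ of a shortest nonzero vector of $a_tA\Z^m$ is such that
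$t^{-1}\log\lambda_1(t)$ converges as $t\to\infty$.

\begin{lemma}\label{lemmaalgebraic}
$1/\balg=\max_L\chi(Y-Y_L)$, where $L$ ranges over all flats.
\end{lemma}
\begin{proof}
Let $x$ be algebraic. We can choose $k_x$ with algebraic entries. For
integers $t\geq1$ choose $\gamma_t$ with $g_t\gamma_t$ reduced, and put
$c_t=c(g_t\gamma_t)$. By Lemma \ref{lemmareduction}(ii) and the subspace
theorem in each $V_i$, the vectors $c_t/t$ converge to some $z\in\ka^+$. Let
$J=\{\alpha_i:\alpha_i(z)=0\}$. For $\alpha_i\notin J$, Lemma
\ref{lemmareduction}(iii) shows that $\gamma_te_i$ is eventually equal, up
to sign, to a fixed vector $\vv_i$. The function $-\log\|g_t\vv_i\|$ is
concave by \eqref{monotone}, so its derivative tends to $\omega_i(z)$.

Let $t$ be large, and let $w$ be a type of $g_{t'}\gamma_tB$ at precision
$\eta$, where $t'\in[t,t+T_\eta]$. Lemma \ref{lemmatypes}(ii) gives
$\pi_J(w^{-1}Y)=z+O(\eta)$. Hence $wc_t/t=Y_L+O(\eta)$ for $L=w\ka_J$. Apply
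Lemma \ref{lemmapoint}, let $t\to\infty$, and then let $\eta\to0$. We obtain
$1/\beta(x)\leq\max_L\chi(Y-Y_L)$.

Conversely, fix a flat $L$. For each block $S$ choose a totally real field
of degree $|S|$, and form the matrix whose columns are the conjugates of the
elements of an integral basis. Assemble these into a block diagonal matrix
$A$, and rescale one row so that $\det A=1$. Then $x=A^{-1}o$ is algebraic.
In what follows constants may depend on $A$. The vector $Y-Y_L$ has sum zero
on each block. So by Dirichlet's unit theorem,
\[
a_tA=\exp(-tY_L)\,m_t\,\delta_t ,
\]
where $m_t\in\SL_n(\R)$ and $\delta_t\in\Gamma$ are block diagonal and $m_t$
is bounded.

Let $t$ be large, and let $\vv$ be the primitive vector of a rational point
$v$ with $d(x,v)\leq e^{-t}$. By \eqref{dilation}, $a_tAv$ lies in a fixed
compact subset of $\UU$. So by \eqref{ell},
\[
\|a_tA\vv\|\lesssim|\ell(a_tA\vv)|\lesssim e^{-t\chi(Y)}H(v).
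\]
Let $\mathrm{pr}$ be the orthogonal projection of $V_\chi$ to the eigenspace
of $Y_L$ which contains $e_\chi$. It preserves $V_\chi(\Z)$ and commutes
with block diagonal matrices. Thus
$\mathrm{pr}(a_tA\vv)=e^{-t\chi(Y_L)}m_t\,\mathrm{pr}(\delta_t\vv)$. This
vector is nonzero because $\ell(a_tA\vv)\neq0$. Since
$\mathrm{pr}(\delta_t\vv)$ is integral, we get
$\|a_tA\vv\|\gtrsim e^{-t\chi(Y_L)}$. Therefore
$h_x(t)\geq t\chi(Y-Y_L)-O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremalgebraic}]
Here
\[
Y=(2,1,1,1,0,0,0,0)-\tfrac58(1,\ldots,1),\qquad
\chi=(7,3,3,3,-4,-4,-4,-4),
\]
so $\chi(Y)=23$. The set $S=\{1,5,6\}$ has $Y(S)=1/8$ and $\chi(S)=-1$. For
the partition into $S$ and its complement, \eqref{blocks} gives
$\chi(Y_L)=-\frac1{24}-\frac1{40}=-\frac1{15}$. By Lemma
\ref{lemmaalgebraic}, $1/\balg\geq346/15$.
\end{proof}

\begin{example*}
Take complete flags in $\R^6$ and
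$\chi=\omega_1+3\omega_2+5\omega_3+3\omega_4+\omega_5$. Let $L$ correspond
to the partition $\{1,4,5\},\{2,3,6\}$. Then $\chi=3(Y-2Y_L)$, and one finds
$\chi(Y)=103/2$, $|\chi|\,|Y|=105/2$ and $\chi(Y_L)=-1/2$. By Corollary
\ref{corollarybound} and Lemma \ref{lemmaalgebraic},
$\bmin=\balg=1/52$, whereas $\beta(X)=2/103$.
\end{example*}

\subsection{Points which are worse than algebraic points}
The maximum in Lemma \ref{lemmaalgebraic} is the maximum of $\kappa(s)$ over
the generalized paths $s(t)=tY_L$, in which all blocks move at once. We will
do better by moving the blocks one after another.

\begin{lemma}\label{lemmaladder}
Let $S_0,\ldots,S_l$ be a partition of $\{1,\ldots,n\}$ such that $Y(S_j)=0$
for all $j$, and such that $Y$ does not vanish identically on $S_j$ for any
$j\geq1$. Suppose that
\[
\sum_{j=1}^lj\,\chi(S_j)>2\Delta,\quad\text{where}\quad
\Delta=\max_{j\geq1}\max_{i\in S_j}\Big(\chi_i-\frac{\chi(S_j)}{|S_j|}\Big).
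\]
Then $\bmin<\beta(X)$.
\end{lemma}
\begin{proof}
Let $z\in\ka$ be constant on each block, with a value which drops by $1$
from $S_{j-1}$ to $S_j$. Then $\chi(z)=-\sum_jj\chi(S_j)$. Fix a small
$\eps>0$. We will build a generalized path from $z$ to $(1+\eps)z$.

Suppose that the current point $s$ is constant on the blocks and is close to
$z$. Fix $j\geq1$, and choose $p,q\in S_j$ with $Y_p>0>Y_q$. Perform the
following moves, keeping all other blocks intact and hence at rest.
\begin{itemize}
\item[1.] Split $S_j$ into $\{p\}$ and $S_j\setminus\{p\}$. Slide until
$s_p$ has risen to the level of $S_{j-1}$.
\item[2.] Slide for a short time with the blocks $S_{j-1}\cup\{p\}$ and
$S_j\setminus\{p\}$. This increases $s(S_{j-1})$ by any prescribed small
amount $\delta_j>0$.
\item[3.] Exchange $s_p$ and $s_q$. Since $s_p>s_q$ and $Y_p>Y_q$, this is a
fold.
\item[4.] Slide with the blocks $S_{j-1}$, $\{q\}$ and $S_j\setminus\{q\}$.
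Now $s_q$ falls and the rest of $S_j$ rises. Stop when they meet.
\end{itemize}
At the end $s$ is again constant on the blocks. The only change is that the
amount $\delta_j$ has passed from $s(S_j)$ to $s(S_{j-1})$. Do this for
$j=1,\ldots,l$ in turn, with
\[
\delta_j=\eps\,z(S_0\cup\cdots\cup S_{j-1})>0 .
\]
Each sum $s(S_j)$ changes by $\eps z(S_j)$ in total, so we arrive at
$(1+\eps)z$.

At every moment of the $j$th round we have
\[
s=z+u\Big(\ee_i-\frac{\mathbf 1_{S_j}}{|S_j|}\Big)+O(\eps),
\]
where $i\in\{p,q\}$ and $0\leq u(1-1/|S_j|)\leq1+O(\eps)$. Since
$|S_j|\geq2$, we get $\chi(s)\leq\chi(z)+2\Delta+O(\eps)$. For small $\eps$
this is a negative constant. If the whole path lasts a time $T$, start it at
time $t_0=T/\eps$. It then ends at time $(1+\eps)t_0$, so it extends to a
self-similar generalized path with $\kappa(s)>\chi(Y)$. Now apply Corollary
\ref{corollarygeneralized} and Theorem \ref{theoremformula}.
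\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremreal}]
In case (i) we may assume that $a>b$, by passing to orthogonal complements.
With superscripts denoting repetition, and after multiplying $\chi$ by a
positive constant, we have
\begin{align*}
\text{(i)}\quad&Y=(1^m,0,(-1)^m),&&
\chi=Y-\sigma\big(\ee_{m+1}-\tfrac1n(1,\ldots,1)\big),&&
\sigma=\tfrac{a-b}{a+b};\\
\text{(ii)}\quad&Y=(2,1^5,0^8,(-1)^5,-2),&&
\chi=Y-\sigma(\ee_1-\ee_{20}),&&\sigma=\tfrac7{13}.
\end{align*}
The rescaling affects neither the sign of \eqref{blocks} nor the hypothesis
of Lemma \ref{lemmaladder}. In both cases, for every set $S$ the number
$Y(S)$ is an integer and $|\chi(S)-Y(S)|\leq\sigma<1$. So
$Y(S)\chi(S)\geq0$. By \eqref{blocks}, the maximum in Lemma
\ref{lemmaalgebraic} is attained at $L=\{0\}$, and $\balg=\beta(X)$.

It remains to check the hypothesis of Lemma \ref{lemmaladder}. In case (i),
let $S_0=\{m+1\}$, and let $S_1,\ldots,S_m$ be pairs on which $Y$ takes the
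values $1,-1$. Then $\Delta=1$ and $\chi(S_j)=2\sigma/n$ for $j\geq1$. So
$\sum_jj\chi(S_j)=\sigma m(m+1)/(2m+1)>2$.

In case (ii), let $Y$ take the values $2,-1,-1$ on $S_0$ and the values
$1,-1$ on each of $S_1,S_2,S_3$. Let $S_4$ consist of the remaining indices.
Then $\Delta=1$ and $\sum_jj\chi(S_j)=4\sigma=28/13>2$.
\end{proof}

\section{Proof of Theorem \ref{theoremdirichlet}}\label{sectiondirichlet}

The implication (B) $\Rightarrow$ (C) is immediate.

\subsection{Proof of (A) $\Rightarrow$ (B)}
If $\chi$ is balanced, then so is the corresponding weight of $G^k$. So we
may take $k=1$. Use an inner product for which $\chi=\lb Y,\cdot\rb$, and
fix $x\in X(\R)$. It suffices to find arbitrarily large $t$ with
$h_x(t)\leq t\chi(Y)+O(1)$.

Given a large $t_1$, consider the function
\[
E(t,\gamma,z)=t+\lb z,c(g_t\gamma)\rb-\tfrac12|z|^2
\qquad\text{on }[0,t_1]\times\Gamma\times\ka^+ .
\]
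For $z\in\ka^+$, the linear form $\lb z,\cdot\rb$ is a nonnegative
combination of the $\omega_i$. So by Lemma \ref{lemmareduction}(i), in
maximizing $E$ we may assume that $g_t\gamma$ is reduced. By \eqref{linear},
this leaves finitely many possibilities for the vectors $\gamma e_i$. Hence
$E$ attains its maximum at a point $(t_0,\gamma,z)$ with $g_{t_0}\gamma$
reduced.

The maximum is at least $t_1$, and by \eqref{linear} it is $O(1+t_0^2)$. So
$t_0\to\infty$ as $t_1\to\infty$. The vector $z$ is the point of $\ka^+$
nearest to $c(g_{t_0}\gamma)$, and the derivative of $E$ in $t$ is
nonnegative. Thus, with $y_0=y(g_{t_0}\gamma B)$,
\begin{equation}\label{critical}
z=c(g_{t_0}\gamma)+O(1),\qquad\lb z,y_0\rb\geq-1 .
\end{equation}

We now move back from $t_0$ to a time at which Lemma \ref{lemmapoint}
applies. Fix a large constant $T\geq T_{\eta_0}$. For each $j\geq1$ choose
$\tau_j\in[jT,(j+1)T]$ such that $g_{t_0-\tau_j}\gamma B$ has a type $w_j$
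at precision $\eta_0$. Put $\mu_{ij}=\omega_i(w_j^{-1}Y)$.

\begin{claim}\label{claimaverage}
For each $i$ we have $\omega_i(y_0)\leq\sum_{j\geq1}2^{-j}\mu_{ij}$.
\end{claim}
\begin{proof}
The numbers $\mu_{ij}$ are eigenvalues of $Y$ on $V_i$, and any two such
eigenvalues differ by an integer. By \eqref{monotone} and Lemma
\ref{lemmatypes}(ii), $\mu_{ij}$ is therefore nondecreasing in $j$. The
vector $g_{t_0-\tau_j}\gamma e_i$ makes an angle $O(\eta_0)$ with the
$\mu_{ij}$-eigenspace. Relative to its component in that eigenspace,
$a_{\tau_j}$ multiplies the components with larger eigenvalues by at most
$e^{-\tau_j}$. So if $T$ is large, then
\[
\omega_i(y_0)\leq\mu_{ij}+O(e^{-2\tau_j})\leq\mu_{ij}+2^{-j}
\qquad(j\geq1).
\]
If $\mu_{ij}$ does not depend on $j$, let $j\to\infty$. Otherwise, let $j_0$
be the last index with $\mu_{ij_0}=\mu_{i1}$. Then
$\sum_j2^{-j}\mu_{ij}\geq\mu_{ij_0}+2^{-j_0}\geq\omega_i(y_0)$.
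\end{proof}

Since $\lb z,w_j^{-1}Y\rb=\chi(w_jz)$, Claim \ref{claimaverage} and
\eqref{critical} give $\sum_j2^{-j}\chi(w_jz)\geq-1$. Also
$\sum_j2^{-j}(j-2)=0$. So for any constant $A>0$ there is $j$ with
\[
\chi(w_jz)\geq A(j-2)-1 .
\]
Put $t=t_0-\tau_j$. Since $|z|\lesssim t_0$, we have $t\geq t_0/2$ if $A$
and $t_0$ are large. Moreover $c(g_t\gamma)=z+O(j)$, so $g_t\gamma$ is
$O(j)$-reduced. Lemma \ref{lemmapoint} gives
\[
h_x(t)\leq t\chi(Y)-A(j-2)+O(j)\leq t\chi(Y)+2A,
\]
provided that $A$ exceeds the implied constant. That constant does not
depend on $x$, and the proof is complete. \qed

\subsection{Proof of (C) $\Rightarrow$ (A)}
Suppose that $\chi$ is not balanced. By a \emph{loop} we mean a generalized
path on a compact interval which starts and ends at $0$.

\begin{claim}
There is a loop $\sigma$ with $\int\chi(\sigma(t))\,dt<0$.
\end{claim}
\begin{proof}
Suppose not. Let $\ka'\subset\ka$ correspond to a simple factor on which
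$\chi$ is not a multiple of $\lb Y,\cdot\rb$. The component of $Y$ in $\ka'$
is nonzero, since otherwise $\chi$ would vanish on $\ka'$. Let
$z_+\in\ka'$ be a fundamental coweight, and let $z_-$ be the antidominant
element of $Wz_+$. Then $\lb Y,z_+\rb>0>\lb Y,z_-\rb$. Every $z\in Wz_+$
spans a flat, can be reached from $z_+$ by folds, and can be folded to
$z_-$. Put $R(z)=\chi(z)/\lb Y,z\rb$ when the denominator is nonzero.

Suppose that $z$ can be folded to $z'$, and that
$\lb Y,z\rb>0>\lb Y,z'\rb$. Slide from $0$ to $z$ along $\R z$, fold to
$z'$, and slide back to $0$ along $\R z'$. The integral of $\chi$ over this
loop is $\frac12|z|^2(R(z)-R(z'))$. The vector $-z'$ can be folded to $-z$,
and this gives a loop with the opposite integral. So $R(z)=R(z')$. Taking
first $z=z_+$ and then $z'=z_-$, we see that $R$ is constant on the part of
$Wz_+$ where it is defined.

Now let $z\in Wz_+$ satisfy $\lb Y,z\rb=0$. Then a slide along $\R z$ is
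stationary. Slide out to $z_+$, fold to $z$, wait there for a long time,
fold to $z_-$, and slide back. This shows that $\chi(z)\geq0$. The same
argument for $-z$ shows that $\chi(z)\leq0$.

Thus $\chi$ is a multiple of $\lb Y,\cdot\rb$ on $Wz_+$. This orbit spans
$\ka'$, and we have a contradiction.
\end{proof}

Rescale the loop so that it is defined on $[0,1]$. For a small $\delta>0$
put $\lambda=1+\delta$, and define a self-similar generalized path by
$s(1+\delta u)=\delta\sigma(u)$ for $0\leq u\leq1$. The function
$\varphi(\tau)=\chi(s(\lambda^\tau))/\lambda^\tau$ has period $1$, and it
has bounded variation on $[0,1]$. Its mean is
\[
\frac{\delta^2}{\log\lambda}\int_0^1\frac{\chi(\sigma(u))}{(1+\delta u)^2}\,du,
\]
which is negative if $\delta$ is small.

Now run $k$ copies of $s$ out of phase, by putting
$s_j(t)=\lambda^{-j/k}s(\lambda^{j/k}t)$ for $1\leq j\leq k$. Then
$(s_1,\ldots,s_k)$ is a self-similar generalized path for $G^k$, and for
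$t=\lambda^\tau$ we have
\[
\frac1{kt}\sum_{j=1}^k\chi(s_j(t))=\frac1k\sum_{j=1}^k\varphi(\tau+j/k).
\]
As $k\to\infty$, the right side converges to the mean of $\varphi$,
uniformly in $\tau$. So $\kappa(s_1,\ldots,s_k)>k\chi(Y)=1/\beta(X^k)$ for
all large $k$. By Corollary \ref{corollarygeneralized} and Theorem
\ref{theoremformula}, (C) fails. \qed

\section{Open questions}\label{sectionquestions}

\begin{question}[Closed forms]
Is the supremum in Theorem \ref{theoremformula} attained by a self-similar
generalized path? Is $\bmin$ always algebraic? What is its exact value in
the examples of Theorem \ref{theoremreal}?
\end{question}

\begin{question}[A single factor]
For which unbalanced heights does Dirichlet's theorem hold on $X$ itself?
\end{question}

\begin{question}[Non-split groups]
What replaces Theorem \ref{theoremformula} when $G$ is not split over $\Q$?
\end{question}

\appendix
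\section{Chevalley groups and the distance $d$}\label{appendix}

The following facts about $G$ are standard; see \cite{Steinberg}. Let $B$ be
the Borel subgroup determined by $\Pi$, with unipotent radical $N$, and let
$B^-$ and $P^-$ be the subgroups opposite to $B$ and $P$. For $J\subset\Pi$,
the group $W_J$ is generated by the reflections $r_\alpha$, $\alpha\in J$. A
Chevalley basis determines the group $\Gamma=G(\Z)$ and a maximal compact
subgroup $K$ with $G(\R)=K\exp(\ka)N(\R)$. The group $N(\Z)$ is cocompact in
$N(\R)$. Each $w\in W$ has a representative in $K\cap\Gamma$, which we also
call $w$. For each root $\alpha$ there is a homomorphism
$\phi_\alpha:\SL_2\to G$ defined over $\Z$. It maps the upper and lower
unipotent subgroups to the root groups of $\alpha$ and $-\alpha$, and it
maps $\mathrm{diag}(e^u,e^{-u})$ to $\exp(u\alpha^\vee)$.

Each of the representations $V=V_i,V_\chi$ contains a $\Gamma$-stable
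lattice $V(\Z)$ which is the direct sum of its weight components. It also
has a $K$-invariant Euclidean norm for which the weight spaces are
orthogonal. We normalize the norm so that the primitive highest weight
vectors $e_i$ and $e_\chi$ have length one. Other choices of lattice and
norm change $H$ only by a bounded factor.

For the distance, see \cite[Chapitre 2]{Saxce1}. We take $d$ to be
$K$-invariant. Each element of $G(\R)$ preserves the distribution which
defines $d$, and so acts on $X(\R)$ as a bi-Lipschitz map. The open cell
$\UU=P^-(\R)o$ is a copy of the unipotent radical of $P^-(\R)$, which is a
Carnot group. Let $d_0$ be its left-invariant Carnot--Carath\'eodory
distance. Closed balls for $d_0$ are compact, the distances $d$ and $d_0$
are comparable on compact subsets of $\UU$, and
\begin{equation}\label{dilation}
d_0(a_tp,a_tp')=e^t\,d_0(p,p').
\end{equation}

Finally, let $\ell(\vv)$ be the coefficient of $e_\chi$ in $\vv\in V_\chi$.
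It is an integer if $\vv\in V_\chi(\Z)$, and it is nonzero if $\vv$
represents a point of $\UU$. For $z\in\ka$ we have
\begin{equation}\label{ell}
\ell(\exp(z)\vv)=e^{\chi(z)}\ell(\vv),\qquad
|\ell(\vv)|\leq\|\vv\|\lesssim|\ell(\vv)| .
\end{equation}
The last inequality holds when $\vv$ represents a point in a fixed compact
subset of $\UU$, with a constant depending on that subset.

\end{document}
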